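\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\OM}{\Omega\mathcal{M}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[Teichm\"uller curves with zeros of bounded order]{Uniform finiteness of algebraically primitive Teichm\"uller curves with zeros of bounded order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that for every $m$ there are only finitely many algebraically primitive Teichm\"uller curves, in all genera $g>2$ together, generated by differentials whose zeros have order at most $m$. In particular, the principal strata of large genus contain none. More generally, the genus is bounded in terms of the zeros attached to any one cylinder.
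\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}
A translation surface $(X,\omega)$ of genus $g$ is a \emph{Veech surface} if its $\mathrm{GL}^+(2,\R)$-orbit is closed. The image of the orbit in $\mathcal M_g$ is then a \emph{Teichm\"uller curve}. The traces of the Veech group generate a totally real field $K$ with $[K:\Q]\le g$. When equality holds, the surface and the curve are called \emph{algebraically primitive}.

There are infinitely many such curves in $\OM_2(2)$ \cite{Cal04,McM03}, and exactly one in $\OM_2(1,1)$ \cite{McM06}. For each fixed $g>2$ there are finitely many, by a theorem of Eskin--Filip--Wright \cite{EFW}. That theorem was preceded by work of M\"oller \cite{Mol08}, Bainbridge--M\"oller \cite{BM}, Matheus--Wright \cite{MW} and Bainbridge--Habegger--M\"oller \cite{BHM}. Complete lists have been obtained in hyperelliptic components. Winsor \cite{Winsor} treated $\OM_3(2,2)^{\mathrm{hyp}}$. Lee treated $\OM_g(g-1,g-1)^{\mathrm{hyp}}$ for $g\ge3$ \cite{Lee1} and $\OM_g(2g-2)^{\mathrm{hyp}}$ for $g\ge5$ \cite{Lee2}. In these components only the regular polygons occur.

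The finiteness theorems above concern one genus at a time. Lee's theorems hold in unbounded genus, but they depend on an explicit Harder--Narasimhan filtration of the Hodge bundle, which is not available in a general stratum. In this paper we prove a finiteness theorem that is uniform in the genus and needs no assumption on the component.

\begin{theorem}\label{thm:finite}
For every $m\ge1$, there are only finitely many algebraically primitive Teichm\"uller curves, in all genera $g\ge3$ together, generated by differentials whose zeros all have order at most $m$. In particular, the principal stratum $\OM_g(1,\dots,1)$ contains no algebraically primitive Teichm\"uller curve when $g$ is large.
\end{theorem}

The bound on the orders cannot be dropped, because of the regular polygons. However, it is enough to impose it on slightly more than half of the zeros, counted with multiplicity.

\begin{theorem}\label{thm:half}
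For all $m\ge1$ and $\varepsilon>0$ there is $g_0(m,\varepsilon)$ with the following property. If $g>g_0(m,\varepsilon)$ and $\OM_g(m_1,\dots,m_n)$ contains an algebraically primitive Teichm\"uller curve, then
\[
 \sum_{m_i\le m}m_i\le(1+\varepsilon)(g-1)
 \qquad\text{and}\qquad n\le(1+\varepsilon)(g-1).
\]
\end{theorem}

Both results come from a statement about a single cylinder. For a cylinder $C$, let $k(C)$ be the sum of the orders of the zeros that lie on $\partial C$ or are joined to $\partial C$ by a chain of saddle connections parallel to $C$.

\begin{theorem}\label{thm:cylinder}
For every $k$ there is $g_1(k)$ such that every algebraically primitive Veech surface containing a cylinder $C$ with $k(C)\le k$ has genus at most $g_1(k)$.
\end{theorem}

The constants $g_0$ and $g_1$ are effectively computable, but very large. We do not list the exceptions in Theorem~\ref{thm:finite}. We also obtain nothing in strata dominated by zeros of large order, such as $\OM_g(2g-2)$.

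\subsection{Strategy of proof}
\begin{itemize}
\item In Section~\ref{sec:periods}, we show that the limiting periods at a cusp are given by one element of $K\otimes\C$, and that this element acts \emph{locally} on the dual graph. So a cylinder with bounded $k(C)$ forces many cross-ratios, on all components, into one multiplicative group of bounded rank.
\item In Section~\ref{sec:graph}, we use a positivity property of this element to restrict the dual graph.
\item In Section~\ref{sec:shapes}, we apply the theorem of Evertse--Schlickewei--Schmidt on unit equations. Away from small clusters, the components have only boundedly many shapes.
\item In Section~\ref{sec:genus}, we place a generator of $K$ in a polynomial system of bounded size, and bound $[K:\Q]$ by B\'ezout's theorem.
\end{itemize}

The method of specializing the torsion and real multiplication conditions to a cusp is due to McMullen \cite{McM06}, M\"oller \cite{Mol08} and the authors of \cite{BM,BHM}. Our starting point was \cite{Lee1}, where Galois automorphisms are applied to the data at a cusp to obtain conclusions in every genus. Lemma~\ref{lem:energy} is an instance of the classical area method of Grunsky. The new ingredient is the locality and the bound on the rank that it gives.

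\subsection{Cusps of Teichm\"uller curves}
Throughout, $(X,\omega)$ is an algebraically primitive Veech surface of genus $g\ge3$. We use the following facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} In the direction of any saddle connection, $X$ is a union of cylinders with commensurable moduli \cite{Veech}. Hence a multitwist in these cylinders is affine.
\item\label{F2} The field $K$ acts on $H_1(X,\Q)\cong K^2$. The action is self-adjoint for the intersection form and commutes with the affine group. On every surface in the orbit it preserves the Hodge decomposition, and the generating differential is an eigenform \cite{Mol06a}.
\item\label{F3} On every surface in the orbit, the difference of any two zeros is a torsion point of the Jacobian \cite{Mol06b}.
\end{enumerate}

Assume that the horizontal direction is periodic. The \emph{dual graph} $\Gamma$ has a vertex $w$ for each connected component of the union of the horizontal saddle connections. It has an edge $e$ for each horizontal cylinder, oriented upward from $e^-$ to $e^+$. Let $c_e$ be the circumferences, and let $\mu_e$ be positive integers proportional to the moduli. Put
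\[
 H=H_1(\Gamma,\Q),\qquad \langle\gamma,\delta\rangle=\sum_e\mu_e\gamma_e\delta_e.
\]
The vector $c=(c_e)$ lies in $H_\R$. Its entries are nonzero, so $\Gamma$ has no separating edge. Every edge $e$ has an initial \emph{end} $p$ and a terminal end $p'$, and we write $\gamma_p=\gamma_e$ and $\gamma_{p'}=-\gamma_e$. The \emph{valence} of a vertex is the number of ends at it. A \emph{circuit} is a simple closed edge path, and may have length one or two.

Attach to $w$ a half-infinite cylinder for each end $p$ at $w$, and close it up by a point $x_p$. This gives a compact Riemann surface $P_w$, on which $2\pi i\omega$ has a simple pole of residue $c_p$ at $x_p$. The coordinate $\zeta_p=\exp(2\pi i\int\omega/c_p)$ identifies the half-infinite cylinder with the punctured unit disc. For suitable constants $\epsilon_e$ with $|\epsilon_e|=1$, the surfaces $X_t$ obtained by the gluings
\[
 \zeta_p\zeta_{p'}=\epsilon_e t^{\mu_e},\qquad 0<|t|<1,
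\]
lie in the orbit of $(X,\omega)$.

\begin{proposition}\label{prop:cusp}
Every $P_w$ is a sphere, and $H$ is a one-dimensional $K$-vector space. After rescaling $\omega$, we have $c_e\in K$, and $\kappa\,\sigma(c)=\sigma(\kappa)\sigma(c)$ for all $\kappa\in K$ and all embeddings $\sigma\colon K\to\R$. In particular, $c$ lies in no proper rational subspace of $H_\R$.
\end{proposition}

\begin{proof}
Let $A\subset H_1(X,\Q)$ be the span of the core curves. It is the image of $T-1$ for an affine multitwist $T$, so it is $K$-stable. It is nonzero and isotropic, so $\dim_\Q A=g$. Intersection with the core curves identifies $H$ with both $H_1(X,\Q)/A$ and $A^*$. Thus $\dim_\Q H=g$, which forces every $P_w$ to have genus zero. The vector $c$ is the restriction of $\omega$ to $A$, so it is an eigenvector for $K$. Its $g$ conjugates form a basis of $H_\R$.
\end{proof}

It follows that the valence of $w$ is two more than the total order of the zeros on $P_w$. In particular, it is at least three.

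\section{Consequences of torsion and real multiplication}\label{sec:periods}

\subsection{Periods at the cusp}
On each $P_w$, choose a zero $z_w$ of $\omega$ and a coordinate $\xi$ with $z_w=\infty$. For $\gamma\in H_1(\Gamma,\Z)$, set
\[
 F_{w,\gamma}(\xi)=\prod_{p\text{ at }w}(\xi-x_p)^{\gamma_p},
\]
so that $F_{w,\gamma}(z_w)=1$. Let $F_p(\gamma)$ be the leading coefficient of $F_{w,\gamma}$ at $x_p$ in the coordinate $\zeta_p$. Thus
\begin{equation}\label{eq:leading}
 F_p(\gamma)=k_p^{\gamma_p}\prod_{q\ne p}(x_p-x_q)^{\gamma_q}
\end{equation}
for a constant $k_p\ne0$. For an edge $e$ with initial end $p$ and terminal end $p'$, put
\[
 R_e(\gamma)=\epsilon_e^{\gamma_e}F_p(\gamma)/F_{p'}(\gamma).
\]

\begin{proposition}\label{prop:periods}
The action of $K$ on $H$ is self-adjoint for $\langle\ ,\ \rangle$. Moreover:
\begin{enumerate}
\item There is $\alpha\in K\otimes_\Q\C$, independent of the choice of the zeros $z_w$, such that
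\[
 \log R_e(\gamma)\equiv\mu_e(\alpha\gamma)_e\pmod{2\pi i\Q}
\]
for all edges $e$ and all $\gamma\in H_1(\Gamma,\Z)$.
\item The value of $F_{w,\gamma}$ at any zero of $\omega$ on $P_w$ is a root of unity.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\theta_\gamma$ be the holomorphic form on $X_t$ with period $2\pi i\gamma_e$ on the core curve of $e$. These forms extend over $t=0$ as a section of the relative dualizing sheaf, equal to $d\log F_{w,\gamma}$ on $P_w$ \cite[Chapter~III]{Fay}. Let $b_e$ be a path from $z_{e^-}$ to $z_{e^+}$ that crosses the core curve of $e$ once and no other core curve. Let $t\to0$ along a ray. Integrating across the neck gives
\begin{equation}\label{eq:asymptotic}
 \int_{b_e}\theta_\gamma=\mu_e\gamma_e\log t+\log R_e(\gamma)+o(1)
\end{equation}
for a suitable branch of $\log R_e(\gamma)$.

Choose a $K$-stable complement to $A$ in $H_1(X,\Q)$, and let $\tilde\delta$ be the lift of $\delta\in H$ to it. Put $\Pi_t(\gamma,\delta)=\int_{\tilde\delta}\theta_\gamma$. By \ref{F2}, we have $\kappa^*\theta_\gamma=\theta_{\kappa\gamma}$, and hence $\Pi_t(\kappa\gamma,\delta)=\Pi_t(\gamma,\kappa\delta)$ for $\kappa\in K$. By \eqref{eq:asymptotic}, the difference $\Pi_t-\langle\ ,\ \rangle\log t$ converges. So $K$ is self-adjoint for $\langle\ ,\ \rangle$, and $\Pi_t(\gamma,\delta)=\langle\alpha(t)\gamma,\delta\rangle$ for an operator $\alpha(t)$ commuting with $K$. Since $\dim_KH=1$, we get $\alpha(t)\in K\otimes\C$. We write $\alpha(t)=\log t+\alpha+o(1)$.

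Let $b$ be any path between zeros. By \ref{F3}, there is a class $\eta\in H_1(X,\Q)$ such that $\int_b$ and $\int_\eta$ agree on holomorphic forms. As a real class, $\eta$ depends continuously on $t$, so it is constant. Let $\delta\in H$ be its image. Then
\[
 \int_b\theta_\gamma\equiv\langle\alpha(t)\gamma,\delta\rangle\pmod{2\pi i\Q},
\]
and the difference of the two sides does not depend on $t$.

Take $b=b_e$. The coefficients of $\log t$ show that $\langle\gamma,\delta\rangle=\mu_e\gamma_e$ for every $\gamma$. The constant terms then give (1). Next take a path $b$ inside $P_w$ from $z_w$ to another zero $z$. The integral converges to $\log F_{w,\gamma}(z)$. So $\delta=0$, and (2) follows.
\end{proof}

\subsection{Positivity}

\begin{lemma}\label{lem:energy}
Let $x_p\in\C$ be finitely many distinct points. For a real vector $\gamma=(\gamma_p)$ with sum zero, put $u_\gamma=\sum_p\gamma_p\log|\xi-x_p|$. Let $c$ be such a vector with nonzero entries, and suppose that $u_c$ vanishes at every zero of $\sum_pc_p\,d\xi/(\xi-x_p)$ on $\Pone$.

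Then $\{u_c\ne0\}$ is a union of discs $D_p\ni x_p$, with coordinates $\zeta_p$ such that $u_c=c_p\log|\zeta_p|$. Let $L_p(\gamma)$ be the value at $x_p$ of $u_\gamma-\gamma_p\log|\zeta_p|$. Then $L_p(c)=0$ for all $p$, and
\[
 Q(\gamma):=-\sum_p\gamma_pL_p(\gamma)\ge0,
\]
with equality only when $\gamma\in\R c$.
\end{lemma}

\begin{proof}
The function $u_c$ has no critical points where it is nonzero. So every component of $\{u_c\ne0\}$ is a disc containing one pole, and the first assertion and $L_p(c)=0$ follow.

Consider the Dirichlet integral of $u_\gamma$ outside the discs $|\zeta_p|<\rho$. By Green's formula it equals
\[
 -2\pi\sum_p\gamma_p\bigl(\gamma_p\log\rho+L_p(\gamma)\bigr)+o(1)\qquad\text{as }\rho\to0.
\]
On the other hand, the $D_p$ cover $\Pone$ up to measure zero, and $h_p=u_\gamma-\gamma_p\log|\zeta_p|$ is harmonic on $D_p$. So the same integral equals
\[
 \sum_p\Bigl(-2\pi\gamma_p^2\log\rho+\int_{D_p}|\nabla h_p|^2\Bigr)+o(1).
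\]
Hence $2\pi Q(\gamma)=\sum_p\int_{D_p}|\nabla h_p|^2$. If this vanishes, then $du_\gamma$ is a constant multiple of $du_c$ on one disc, and so everywhere.
\end{proof}

The lemma applies to each $P_w$, with the coordinates $\zeta_p$ already defined. In this case $L_p(\gamma)=\log|F_p(\gamma)|$, and we write $Q_w$ for $Q$. Define
\[
 \beta=-\operatorname{Re}\alpha\in K\otimes\R.
\]
Taking real parts in Proposition~\ref{prop:periods} gives, for $\gamma\in H_\R$,
\begin{equation}\label{eq:beta}
 \mu_e(\beta\gamma)_e=L_{p'}(\gamma)-L_p(\gamma),
 \qquad \langle\beta\gamma,\gamma\rangle=\sum_wQ_w(\gamma).
\end{equation}

\begin{corollary}\label{cor:irreducible}
The kernel of $\beta$ is $\R c$. No proper nonzero rational subspace of $H_\R$ is preserved by $\beta$.
\end{corollary}

\begin{proof}
The first statement follows from \eqref{eq:beta}, Lemma~\ref{lem:energy} and the connectedness of $\Gamma$. Since $\beta$ is self-adjoint, the orthogonal projection onto $\R c$ is a polynomial in $\beta$. By Proposition~\ref{prop:cusp}, no nonzero rational vector is orthogonal to $c$. So a nonzero invariant rational subspace contains $c$, and hence is all of $H_\R$.
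\end{proof}

\subsection{Local endomorphisms}
Let $N(e)$ be the set of edges meeting $e^-$ or $e^+$. We call $\kappa\in K$ \emph{local} if, for every edge $e$, the number $(\kappa\gamma)_e$ depends only on the restriction of $\gamma\in H$ to $N(e)$. The local elements form a $\Q$-subspace $\cA\subset K$ that contains $1$.

\begin{lemma}\label{lem:rank}
We have $\alpha\in\cA\otimes\C+2\pi iK$ and $\beta\in\cA\otimes\R$. There is a subgroup $G\subset\C^\times$ of rank at most $\dim\cA$ that contains all roots of unity and all the numbers $R_e(\gamma)$, for every choice of the zeros $z_w$. Moreover,
\[
 \dim\cA\le\#N(e)\qquad\text{for every edge }e.
\]
\end{lemma}

\begin{proof}
Write $\alpha=2\pi i\kappa_0+\sum_{j\ge1}\lambda_j\kappa_j$, where $\kappa_j\in K$ and $2\pi i,\lambda_1,\lambda_2,\dots$ are linearly independent over $\Q$. If an integral cycle $\gamma$ vanishes on $N(e)$, then $R_e(\gamma)=1$. So $(\alpha\gamma)_e\in2\pi i\Q$, and $(\kappa_j\gamma)_e=0$ for all $j\ge1$. Thus these $\kappa_j$ are local, which proves the first assertion.

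Now rewrite the sum so that $\kappa_1,\kappa_2,\dots$ is a basis of $\cA$. We can then take $G=\exp(2\pi i\Q+\sum_j\lambda_j\Q)$.

Finally, fix $e$. The functional $\gamma\mapsto\gamma_e$ is nonzero, and every nonzero $\kappa\in K$ is invertible. So the map sending $\kappa\in\cA$ to the functional $\gamma\mapsto(\kappa\gamma)_e$ is injective. Its image lies in a space of dimension at most $\#N(e)$.
\end{proof}

\begin{lemma}\label{lem:three}
We have $\dim\cA\ge3$.
\end{lemma}

\begin{proof}
Suppose that $\cA$ is spanned by $1$ and $\kappa$, so that $\alpha\equiv\lambda_0+\lambda_1\kappa$ modulo $2\pi iK$. Extend an embedding $\sigma$ of $K$ to an automorphism $\tau$ of $\C$.

On each $P_w$, consider the points $\tau(x_p)$ and the real residues $\sigma(c_p)$. The zeros of the corresponding form are the images under $\tau$ of the zeros of $\omega$. By Proposition~\ref{prop:periods}(2), $u_\gamma$ vanishes at them for every integral cycle $\gamma$, and hence for $\gamma=\sigma(c)$. So Lemma~\ref{lem:energy} applies. Let $L^\tau_p$ and $Q^\tau_w$ be the resulting forms.

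By \eqref{eq:leading}, $L^\tau_p(\gamma)$ differs from $\log|\tau F_p(\gamma)|$ by a constant multiple of $\gamma_p$. Proposition~\ref{prop:periods}(1) therefore gives real constants $d_e$ such that
\[
 L^\tau_{p'}(\gamma)-L^\tau_p(\gamma)=\mu_e\bigl(\ell\,(\kappa\gamma)_e+d_e\gamma_e\bigr),
 \qquad \ell=-\log|\tau(\exp\lambda_1)|.
\]
The left side vanishes at $\gamma=\sigma(c)$, so $d_e=-\ell\sigma(\kappa)$ for all $e$. Multiplying by $\gamma_e$ and summing, we obtain
\[
 \ell\,\bigl\langle(\kappa-\sigma(\kappa))\gamma,\gamma\bigr\rangle=\sum_wQ^\tau_w(\gamma).
\]
The right side is nonnegative and vanishes only on $\R\sigma(c)$. So $\sigma(\kappa)$ is a simple eigenvalue of $\kappa$, and it is either the largest or the smallest one. This holds for all $g$ embeddings $\sigma$, which contradicts $g\ge3$.
\end{proof}

\section{The dual graph}\label{sec:graph}

The ends at a vertex $w$ fall into \emph{classes}. A class consists either of the two ends of a loop, or of all ends leading to one component of $\Gamma\setminus\{w\}$. Two distinct ends lie in the same class exactly when some circuit passes through $w$ by these two ends. Every class has at least two elements, since $\Gamma$ has no separating edge. A \emph{neighbor} of $w$ is a vertex other than $w$ that is joined to it by an edge.

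\begin{lemma}\label{lem:short}
The space $H$ is spanned by the circuits of length at most four.
\end{lemma}

\begin{proof}
Let $\gamma$ be a circuit of length $l$. By locality, $\beta\gamma$ is a cycle in the subgraph formed by the edges that meet $\gamma$. The homology of this subgraph is spanned by $\gamma$ and by circuits of length at most $\lfloor l/2\rfloor+2$. These circuits are obtained by closing up a path of length one or two by a shortest arc of $\gamma$.

If a shortest circuit had length at least five, it would therefore be an eigenvector of $\beta$, contrary to Corollary~\ref{cor:irreducible}. So the span of the circuits of length at most four is nonzero. It is also preserved by $\beta$, so it equals $H$.
\end{proof}

\begin{lemma}\label{lem:cut}
The four ends at a vertex of valence four form a single class.
\end{lemma}

\begin{proof}
Otherwise $\Gamma$ is a union of two subgraphs $\Gamma^\pm$ that meet only in the vertex $w$, and each contains two of its ends. We get an orthogonal decomposition $H=H^-\oplus H^+$ with both summands nonzero.

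Let $p$ be an end of $\Gamma^-$ at $w$. For local $\kappa$ and $\gamma\in H^-$, the $H^+$-component of $\kappa\gamma$ depends only on $\gamma_p$. It is supported on the edges of $\Gamma^+$ at $w$, and these carry at most one circuit $\delta$. So this component has the form $x(\kappa)\gamma_p\,\delta$, where $x$ is a linear functional on $\cA$. By Corollary~\ref{cor:irreducible}, $\delta$ exists and $x(\beta)\ne0$.

Suppose that $x(\kappa)=0$. Then $\kappa$ preserves $H^-$, and it preserves $H^+$ because it is self-adjoint. Since $\kappa$ commutes with $\beta$, it preserves the image $\R\delta$ of the block $H^-_\R\to H^+_\R$ of $\beta$. So $\kappa$ has a rational eigenvector, and $\kappa\in\Q$. Hence $\dim\cA\le2$, contrary to Lemma~\ref{lem:three}.
\end{proof}

We call a vertex \emph{wide} if one of the following holds:
\begin{itemize}
\item it has at least three neighbors;
\item it has two neighbors, is joined to each by at least two edges, and has valence at least five.
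\end{itemize}
All other vertices are \emph{narrow}.

\begin{lemma}\label{lem:narrow}
A connected set of narrow vertices has at most six elements.
\end{lemma}

\begin{proof}
Narrow vertices have at most two neighbors. So a connected set of seven or more contains five consecutive vertices with exactly two neighbors each. Let $w$ be the middle one.

A circuit passing through $w$ from one neighbor to the other contains all five vertices. By Lemma~\ref{lem:short}, the net flow through $w$ from one neighbor to the other is thus zero for every cycle, and no such circuit exists. So the ends leading to the two neighbors form two different classes, each with at least two elements. Since $w$ is narrow, it has valence four. This contradicts Lemma~\ref{lem:cut}.
\end{proof}

\section{The shapes of the components}\label{sec:shapes}

\subsection{Unit equations}
We use the following theorem \cite[Theorem~1.1]{ESS}. Let $G\subset\C^\times$ be a subgroup of finite rank $r$, and let $a_1,\dots,a_d\in\C^\times$. Then the number of solutions in $G^d$ of
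\[
 a_1y_1+\dots+a_dy_d=1
\]
with no vanishing subsum on the left is bounded by an explicit function of $d$ and $r$ alone.

A \emph{monomial curve} through $y\in(\C^\times)^d$ is a map $v\mapsto(y_1v^{\nu_1},\dots,y_dv^{\nu_d})$ from $\C^\times$, with $\nu_i\in\Z$. We record a standard consequence of the theorem.

\begin{lemma}\label{lem:unit}
Let $Y\subset(\C^\times)^d$ be defined by at most $d'$ polynomials of degree at most $d'$, and let $G$ have rank at most $r$. There is a set $\Phi\subset\C$, of size bounded in terms of $d,d',r$, with the following property. If $y\in Y\cap G^d$, and $\nu_i=0$ for every monomial curve in $Y$ through $y$, then $y_i\in\Phi$.
\end{lemma}

\begin{proof}
Partition the terms of each polynomial, evaluated at $y$, into minimal vanishing subsums. By the theorem, the quotients of the monomials within each subsum take boundedly many values. Fixing the partitions and these values defines a coset of an algebraic subgroup. This coset is contained in $Y$ and has boundedly many components. The component through $y$ is a coset of a subtorus, so by hypothesis the $i$th coordinate is constant on it.
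\end{proof}

\begin{lemma}\label{lem:zeros}
There is an absolute constant $n_0$ such that every $P_w$ contains at most $n_0$ zeros of $\omega$.
\end{lemma}

\begin{proof}
Since the valence is at least three, there are circuits $\gamma,\gamma'$ passing through $w$ by different pairs of ends. The functions $M=F_{w,\gamma}$ and $M'=F_{w,\gamma'}$ have degree one, and their divisors are linearly independent. So the irreducible curve parametrized by $(M,M')$ contains no nonconstant monomial curve. By Proposition~\ref{prop:periods}(2), the zeros of $\omega$ give distinct torsion points on it. Now apply Lemma~\ref{lem:unit} with $r=0$.
\end{proof}

\subsection{Wide vertices}
From here until the end of the proof of Theorem~\ref{thm:cylinder}, we assume that there is a horizontal cylinder $C$ with $k(C)\le k$. The word \emph{bounded} will mean bounded in terms of $k$ alone. The edge $e$ of $C$ satisfies $\#N(e)\le k+4$, so the group $G$ of Lemma~\ref{lem:rank} has bounded rank. If $\Gamma$ has only one vertex, then $2g-2\le k$. We therefore assume that it has at least two.

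Let $s,p,q$ be distinct ends at $w$, where $s$ belongs to an edge $e$ leading to a neighbor $w'$. We say that $s$ \emph{sees} the pair $p,q$ if some circuit $\gamma$ passes through $w$ by $p$ and $q$ and avoids $w'$. In that case \eqref{eq:leading} gives
\begin{equation}\label{eq:sees}
 \frac{x_s-x_p}{x_s-x_q}=R_e(\gamma)^{\pm1}\in G.
\end{equation}
In particular, an end that does not belong to a loop sees every pair in every other class.

We call a set of ends at $w$ \emph{rigid} if all the ratios $(x_s-x_p)/(x_q-x_p)$ formed from it lie in a set of bounded size. This set may grow from one step to the next, but it never depends on $w$ or on $z_w$. A rigid set has bounded size. If $S$ is rigid, and every element of $S'$ lies in a rigid set that contains two elements of $S$, then $S\cup S'$ is rigid.

\begin{proposition}\label{prop:wide}
At a wide vertex, the set of all ends is rigid. Consequently, wide vertices have bounded valence, and their residue vectors $(c_p)_{p\text{ at }w}$ take boundedly many values up to scale.
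\end{proposition}

\begin{proof}
Let $S$ be the set of ends at $w$ that do not belong to loops. We first prove that $S$ is rigid.

\medskip\noindent\textbf{Case 1: $S$ is one class and $w$ has at least three neighbors.}
Take a minimal tree in $\Gamma\setminus\{w\}$ containing all the neighbors, and choose two of its leaves. These leaves are neighbors of $w$. Let $E$ and $E'$ be the sets of ends leading to them.

Deleting a leaf does not disconnect the tree. So every end in $E$ sees every pair in $S\setminus E$, and the same holds for $E'$. For $s\in E$, $s'\in E'$ and $p\in S\setminus(E\cup E')$, we have
\[
 \frac{x_s-x_p}{x_s-x_{s'}}+\frac{x_{s'}-x_p}{x_{s'}-x_s}=1,
\]
and both terms lie in $G$. So every such triple is rigid. Fix one of them. Every other element of $S$ forms such a triple with two of its members, so $S$ is rigid.

\medskip\noindent\textbf{Case 2: all other wide vertices.}
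If $S$ is one class, let $E,E'$ be the sets of ends leading to the two neighbors. Otherwise, let $E,E'$ be any two classes in $S$. In both cases the valence is at least five, by the definition of a wide vertex or by Lemma~\ref{lem:cut}. Each of $E,E'$ has at least two elements, and every element of one sees every pair in the other. It suffices to prove that $E\cup E'$ is rigid.

Take distinct $s,s'\in E$ and distinct $p,p'\in E'$. By \eqref{eq:sees}, the four terms of
\[
 (x_s-x_p)+(x_{s'}-x_{p'})-(x_s-x_{p'})-(x_{s'}-x_p)=0
\]
have their ratios in $G$. A proper subsum vanishes only if $x_s+x_{s'}=x_p+x_{p'}$. If this equality fails, then $\{s,s',p,p'\}$ is rigid.

If $\#E\ge3$, then for given $s,p,p'$ we can choose $s'$ so that the equality fails. So $E\cup\{p,p'\}$ is rigid for every pair $p,p'$, and hence $E\cup E'$ is rigid. The same argument applies if $\#E'\ge3$.

There remains the case $E=\{1,2\}$, $E'=\{3,4\}$ with $x_1+x_2=x_3+x_4$. Since the valence is at least five, there is a pair $p,q$ in a further class, which may be a loop. Put
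\[
 M(\xi)=\frac{\xi-x_p}{\xi-x_q},\qquad y_i=M(x_i),\qquad y=\frac{x_3-x_1}{x_3-x_2}.
\]
The numbers $y,y_1,y_2,y_3$ lie in $G$. Since $M(\infty)=1$, the invariance of the cross-ratio gives
\[
 y\,(y_3-y_2)(1-y_1)=(y_3-y_1)(1-y_2).
\]
Consider a monomial curve of solutions through our point, with exponents $\nu,\nu_1,\nu_2,\nu_3$. Letting $v\to0$, we find
\[
 \nu=\min(\nu_3,\nu_1)+\min(0,\nu_2)-\min(\nu_3,\nu_2)-\min(0,\nu_1).
\]
Letting $v\to\infty$, we find the same formula with maxima in place of minima. The two right sides add up to zero, so $\nu=0$. By Lemma~\ref{lem:unit}, $y$ takes boundedly many values. Since $y$ determines the four points up to an affine map, $E\cup E'$ is rigid.

\medskip\noindent\textbf{Loops.}
Suppose that $w$ has a loop. We claim that $\#S\ge4$. Otherwise $S$ consists of three ends leading to distinct neighbors, and every cycle supported on the edges at $w$ is a combination of loops. By locality, $\beta$ would then preserve the span of the loops at $w$, contrary to Corollary~\ref{cor:irreducible}.

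Choose ends $1,2,3,4\in S$. Let $p,q$ be the ends of a loop, and define $M$ and $y_i=M(x_i)\in G$ as above. The five points $1,y_1,\dots,y_4$ have the same cross-ratios as $\infty,x_1,\dots,x_4$. As $S$ is rigid, this gives one of boundedly many systems of equations for the $y_i$.

Consider a monomial curve of solutions through our point. List the five monomials as $f_1,\dots,f_5$, with exponents $\nu_1\le\dots\le\nu_5$. For $i<j<l<m$, the cross-ratio
\[
 \frac{(f_i-f_j)(f_l-f_m)}{(f_i-f_l)(f_j-f_m)}
\]
vanishes to order $\nu_l-\nu_j$ at $v=0$. It is a nonzero constant, so $\nu_2=\nu_3=\nu_4$. After we divide by $v^{\nu_2}$, three of the five points are constant. The cross-ratios are constant, so all five points are constant. One of the monomials is $1$, so all the exponents vanish.

By Lemma~\ref{lem:unit}, the $y_i$ take boundedly many values. They determine $M$, and hence $x_p$ and $x_q$. So the set of all ends at $w$ is rigid.

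\medskip\noindent\textbf{Residues.}
The valence is now bounded, and hence so are the number and the orders of the zeros on $P_w$. Rigidity holds for every choice of $z_w$. So the cross-ratio of any zero with three poles takes boundedly many values. Thus the divisor of $\omega$ on $P_w$ has boundedly many possibilities up to isomorphism, and it determines the residues up to scale.
\end{proof}

\subsection{Narrow vertices}

\begin{proposition}\label{prop:valence}
Every vertex of $\Gamma$ has bounded valence.
\end{proposition}

\begin{proof}
A narrow vertex has at most two neighbors. So it suffices to bound the number of edges joining two given vertices, and the number of loops at a given vertex.

\medskip\noindent\textbf{Parallel edges.}
Let $w\ne w'$. If these are the only vertices, then one of them meets $C$ and has bounded valence. Otherwise we may assume that $w$ has an end $s$ leading to a third vertex.

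Label the edges joining $w$ to $w'$ by $1,2,\dots$, and let $x_j\in P_w$ and $x_j'\in P_{w'}$ be their poles. The end $s$ sees every pair of these edges. So after an affine change of coordinate, $x_s=0$ and all $x_j$ lie in $G$.

Fix $l>3$. For $j=2,3$, evaluate $R_l$ on the circuit formed by the edges $1$ and $j$. This gives
\[
 y_j:=\frac{(x_l-x_1)(x_l'-x_1')}{(x_l-x_j)(x_l'-x_j')}\in G.
\]
Put $y_1=1$. There are nonzero constants $a_1,a_2,a_3$ with $\sum_ja_j(\xi-x_j')=0$ identically in $\xi$. Hence
\[
 \sum_{j=1}^3\frac{a_j}{y_j(x_l-x_j)}=0.
\]
We regard this as an equation for $(x_l,y_2,y_3)\in G^3$. On a monomial curve with $x_l$ nonconstant, there is a point where $x_l=x_1$. Exactly one term has a pole there, which is impossible. By Lemma~\ref{lem:unit}, there are boundedly many values of $x_l$, and so boundedly many edges.

\medskip\noindent\textbf{Loops.}
Since $\Gamma$ has at least two vertices, $w$ has two ends that do not belong to loops. Place their poles at $0$ and $1$. Fix two loops at $w$, with poles $\xi_1,\xi_1'$ and $\xi_2,\xi_2'$. For any further loop, with poles $x$ and $y$, put $M(\xi)=(\xi-x)/(\xi-y)$. Then $G$ contains
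\[
 a=M(0),\qquad b=M(1),\qquad M(\xi_1)/M(\xi_1'),\qquad M(\xi_2)/M(\xi_2').
\]
The last two numbers are rational functions of the first two, because
\[
 y=\frac{b-1}{b-a},\qquad M(\xi)=1+\frac{(1-a)y}{\xi-y}.
\]

Consider a monomial curve of solutions through our point, and suppose that the exponents $\nu_a,\nu_b$ are not both zero. Then $y$ is a nonconstant function of $v$. Indeed, the relation $(1-y)b+ya=1$ with constant $y\ne0,1$ forces $a$ and $b$ to be constant.

At least one of the four fixed poles, say $\xi_1$, differs from the three values
\[
 y|_{v=0},\qquad y|_{v=\infty},\qquad \nu_b/(\nu_b-\nu_a).
\]
Choose $v_0\in\C^\times$ with $y(v_0)=\xi_1$. If $a(v_0)=1$, then $y(v_0)$ equals $1$ when $b(v_0)\ne1$, and equals $\nu_b/(\nu_b-\nu_a)$ when $b(v_0)=1$. Both are excluded, so $a(v_0)\ne1$. Hence $M(\xi_1)$ has a pole at $v_0$, while $M(\xi_1')$ is finite there. So their quotient is not a monomial, a contradiction.

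By Lemma~\ref{lem:unit}, the pair $(a,b)$ takes boundedly many values. This pair determines the loop.
\end{proof}

\section{Bounding the genus}\label{sec:genus}

For $\kappa\in\cA\otimes\R$, let $\lambda(\kappa)$ be its eigenvalue on $c$. We shall choose a rational element $\kappa\in\cA$ close to $\beta$, and write $\lambda=\lambda(\kappa)\in K$. By Corollary~\ref{cor:irreducible}, $\lambda$ is then a simple eigenvalue of $\kappa$. So it has $g$ distinct Galois conjugates.

Order the ends at each wide vertex, and normalize its residue vector so that the first entry is $1$. By Proposition~\ref{prop:wide}, only boundedly many different vectors occur. Let $\mathbf x\in K^d$ be the point whose first coordinate is $\lambda$ and whose other coordinates list the entries of these vectors. The number $d$ is bounded.

\begin{lemma}\label{lem:polynomial}
Let $\kappa\in\cA$ be close enough to $\beta$. Then there are polynomials $\phi_p\in\Q[T_1,\dots,T_d]$ of bounded degree, one for each end $p$ of $\Gamma$, with the following property. At every vertex $w$, the vector $(\phi_p(\mathbf x))_{p\text{ at }w}$ is a nonzero multiple of $(c_p)_{p\text{ at }w}$.
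\end{lemma}

\begin{proof}
At a wide vertex we take the appropriate variables $T_j$. Let $U$ be a maximal connected set of narrow vertices, and let $E_U$ be the set of edges that meet $U$ or a neighbor of $U$. By Lemma~\ref{lem:narrow} and Proposition~\ref{prop:valence}, $E_U$ has bounded size. Let $H_U$ be the image of $H$ in $\Q^{E_U}$. Consider the following linear conditions on $\gamma\in H_U\otimes\R$:
\begin{enumerate}[label=(\roman*)]
\item at every wide neighbor of $U$, the vector $\gamma$ is proportional to $c$;
\item $(\kappa\gamma)_e=\lambda(\kappa)\gamma_e$ for every edge $e$ meeting $U$.
\end{enumerate}
Condition (ii) makes sense because $\kappa$ is local. The restriction of $c$ is always a solution.

First take $\kappa=\beta$, so that $\lambda(\kappa)=0$. By (i) and Lemma~\ref{lem:energy}, we have $L_p(\gamma)=0$ for all ends $p$ at the wide neighbors. So (ii) and \eqref{eq:beta} give
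\[
 0=\sum_{e\text{ meeting }U}\mu_e\gamma_e(\beta\gamma)_e=\sum_{w\in U}Q_w(\gamma).
\]
Hence $\gamma$ is proportional to $c$ at every vertex of $U$. Since $U$ is connected and the entries of $c$ are nonzero, $\gamma$ is proportional to $c$ on all of $E_U$.

So the solution space is one-dimensional for $\kappa=\beta$. By semicontinuity of the rank, the same holds for all $\kappa$ near $\beta$. For rational $\kappa$, the system has bounded size, and its coefficients are affine functions of $\mathbf x$ with rational coefficients. Cramer's rule now gives the polynomials $\phi_p$ for the ends at $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cylinder}]
We may assume that $g\ge3$ and, by \ref{F1}, that $C$ belongs to a horizontal cylinder decomposition. Let $\Omega\subset\C^d$ be the set where no $\phi_p$ vanishes. For an edge $e$ with initial end $p$ and terminal end $p'$, put $\rho_e=-\phi_p/\phi_{p'}$. Consider the following equations on $\Omega$:
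\begin{enumerate}[label=(\alph*)]
\item $\sum_{p\text{ at }w}\phi_p=0$ for every vertex $w$.
\item $\prod_e\rho_e^{\gamma_e}=1$ for every circuit $\gamma$ of length at most four.
\item For every edge $e$, use locality to write $(\kappa\gamma)_e-T_1\gamma_e$ as a linear form in the entries $\gamma_q$ at $e^-$ and $e^+$. Substitute $\phi_q$ for $\gamma_q$ at $e^-$, and $\rho_e\phi_q$ for $\gamma_q$ at $e^+$, and require the result to vanish.
\end{enumerate}
After clearing denominators, these are polynomial equations of bounded degree with rational coefficients. They define a variety $Z\subset\C^d$. The point $\mathbf x$ lies in $Z\cap\Omega$, and therefore so does $\sigma(\mathbf x)$ for each of the $g$ embeddings $\sigma$.

The polynomials of bounded degree in $d$ variables form a space of bounded dimension. So boundedly many of the equations already define $Z$. By B\'ezout's theorem, $Z$ has boundedly many irreducible components.

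Let $Z_0$ be a component that contains some $\sigma(\mathbf x)$. We claim that $T_1$ is constant on $Z_0$. Let $\gamma$ be any integral cycle. By (b) and Lemma~\ref{lem:short}, a fixed power of $\prod_e\rho_e^{\gamma_e}$ equals $1$ on $Z_0\cap\Omega$. The product itself equals $1$ at $\sigma(\mathbf x)$, so it equals $1$ on the connected set $Z_0\cap\Omega$.

Hence at every point of $Z_0\cap\Omega$ there are nonzero scalars $s_w$ with $\rho_e=s_{e^-}/s_{e^+}$ for all $e$. By (a), the numbers $\phi_p/s_w$ define a nonzero element of $H_\C$. By (c), it is an eigenvector of $\kappa$ with eigenvalue $T_1$. So $T_1$ takes only finitely many values on $Z_0\cap\Omega$, and the claim follows.

The $g$ points $\sigma(\mathbf x)$ have distinct first coordinates $\sigma(\lambda)$. They therefore lie on distinct components of $Z$, and $g$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
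Choose an integer $k\ge2(1+n_0m)/\varepsilon$, where $n_0$ is the constant of Lemma~\ref{lem:zeros}. Suppose that $g>\max(2,g_1(2k))$, and fix a periodic direction.

Call a vertex \emph{heavy} if its zeros have total order greater than $k$. Let $h$ be the number of heavy vertices, so that $h\le(2g-2)/k$. Let $\Lambda$ be the total order of the zeros at the other vertices.

By Theorem~\ref{thm:cylinder}, every edge meets a heavy vertex. So there are at least as many ends at the heavy vertices as at the others. This gives
\[
 \Lambda\le(2g-2-\Lambda)+2h,\qquad\text{that is,}\qquad\Lambda\le g-1+h.
\]
The heavy vertices carry at most $n_0h$ zeros. So both $\sum_{m_i\le m}m_i$ and $n$ are at most
\[
 \Lambda+n_0mh\le g-1+(1+n_0m)h\le(1+\varepsilon)(g-1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
If all zeros have order at most $m$, then $\sum_{m_i\le m}m_i=2g-2$. Theorem~\ref{thm:half} with $\varepsilon=1/2$ gives $g\le g_0(m,1/2)$. By \cite{EFW}, each genus contains only finitely many Teichm\"uller curves whose trace field has degree greater than two.
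\end{proof}

\end{document}
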